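\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Flux}{Flux}

\begin{document}

\title[Thurston's simplicity theorem in class $C^r$]{Thurston's simplicity theorem for volume preserving diffeomorphisms of class $C^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\geq2$ be an integer. We prove that the $C^r$ volume preserving diffeomorphisms with zero flux of a closed connected manifold of dimension at least three form a simple group. The smooth case is due to Thurston and the continuous case to Fathi. The proof rests on an exact linearization of the Jacobian determinant equation in class $C^r$, with control of support in an arbitrary open set. It also shows that a positive function $f$ is the Jacobian of a $C^r$ diffeomorphism supported in $\varOmega$ if and only if $f-1$ is the divergence of a $C^r$ vector field supported in $\varOmega$.
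\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The theorem of Dacorogna and Moser \cite{DM} solves $\det D\varphi=f$ with a gain of one derivative in H\"older spaces. Teixeira \cite{T1} showed that $\varphi$ can be taken equal to the identity near the boundary when $f=1$ there. This control of support is what allows volume preserving maps of class $C^{r,\alpha}$ to be cut and pasted. In the integer classes $C^r$ the gain of a derivative is not available, and basic questions about the volume preserving group have remained unanswered. We show that for $r\geq2$ the gain is not needed, and we use this to extend Thurston's simplicity theorem to these classes.

Let $M$ be a closed connected $n$-manifold with a smooth volume form $\omega$. Let $\Diff^r_\omega(M)_0$ be the identity component, in the $C^r$ topology, of the group of $C^r$ diffeomorphisms preserving $\omega$. It carries the flux homomorphism onto a quotient $H^{n-1}(M;\R)/\Gamma$, whose definition is recalled in Section 8.

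\begin{thm}\label{main}
Let $n\geq3$ and $r\geq2$ be integers. The kernel of
\[
\Flux:\Diff^r_\omega(M)_0\longrightarrow H^{n-1}(M;\R)/\Gamma
\]
is a simple group, and it is the commutator subgroup of $\Diff^r_\omega(M)_0$. The group of volume preserving $C^r$ diffeomorphisms of $\R^n$ that are joined to the identity by a $C^r$-continuous path of such maps, all supported in one ball, is also simple.
\end{thm}

\begin{example*}
On the sphere $S^n$, $n\geq3$, there is no flux. Fix a rotation $R\neq\id$. By Theorem \ref{main}, every element of $\Diff^r_\omega(S^n)_0$ is a finite product of conjugates of $R^{\pm1}$ in that group. Moreover, no nonzero invariant of these maps, continuous or not, is additive under composition.
\end{example*}

The analytic part of the proof reduces the prescribed Jacobian equation in class $C^r$ to its linearization.

\begin{thm}\label{jac}
Let $n,r\geq2$ be integers, $\varOmega\subset\R^n$ an open set and $f$ a positive function on $\R^n$. The following are equivalent:
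\begin{enumerate}
\item $f=\det D\varphi$ for a $C^r$ diffeomorphism $\varphi$ of $\R^n$ such that $\varphi-\id$ has compact support in $\varOmega$;
\item $f-1=\dv V$ for a $C^r$ vector field $V$ with compact support in $\varOmega$.
\end{enumerate}
\end{thm}

In his work on the conservative pasting lemma, Teixeira \cite{T3} asked whether a volume preserving $C^r$ map, $r\geq2$, can be made $C^{r,\alpha}$ near a point by a local, $C^1$-small, volume preserving perturbation of class $C^r$. The answer is affirmative.

\begin{cor}\label{paste}
Let $n,r\geq2$ and $\delta>0$, and let $g$ be a $C^r$ map from the unit ball to $\R^n$ with $\det Dg=1$. There is a $C^r$ map $\widehat g$ with $\det D\widehat g=1$ that is affine near $0$, equals $g$ for $|x|\geq\delta$, and satisfies $\|\widehat g-g\|_{C^1}\leq\delta$.
\end{cor}

\subsection{The simplicity problem in finite regularity.}
For $r=\infty$, Theorem \ref{main} is due to Thurston (see \cite[Chapter 5]{B2}), and Banyaga \cite{B1} proved its symplectic analogue. Fathi \cite{FA} treated volume preserving homeomorphisms for $n\geq3$. For area preserving homeomorphisms of the disc, simplicity fails \cite{CHS}. Without a volume constraint, Mather \cite{MA} proved simplicity in class $C^r$ for $r\neq n+1$. We know of no published result of this kind for volume preserving maps with $r$ a positive integer.

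The known methods do not apply. The smooth proofs use a small divisor theorem, which loses derivatives. Mather reduces the $C^r$ norm by conjugating with a homothety, and homotheties do not preserve volume. There is also a more elementary obstacle. The usual parametrization of the volume preserving group by divergence-free fields \cite{EM} needs elliptic estimates, which fail in $C^r$. The same failure is behind the continuous densities that are not Jacobians of bi-Lipschitz maps \cite{BK,MC}. The results with control of support in \cite{T1,T2} concern H\"older classes. Avila's regularization theorem \cite{AV} works in $C^1$, but it does not parametrize the group.

\subsection{Outline of the proof.}
We first write $\det(I+DY)-1$ as the divergence of a field which is as regular as $Y$, vanishes outside any open set carrying $Y$, and differs from $Y$ by a quadratic term (Theorem \ref{lin}). This parametrizes volume preserving maps by divergence-free fields, with constants independent of the open set.

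We then show that, modulo commutators, the $C^r$ norm of a small map can be divided by any prescribed factor (Theorem \ref{red}). Averaging over random translations makes the $r$-th derivative small outside a set $E$ of small measure. The part of the map carried by $E$ is cut into Whitney pieces, and fractions of each piece are moved by finitely many linear maps until they are spread thinly. A spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, which extends work of Bourgain and Yehudayoff \cite{BY}, makes this possible. The delicate point is that large pieces displace small ones when the maps are composed. Lemma \ref{ins} cancels this displacement by a further conjugation.

Several ideas are borrowed. Reducing the norm modulo commutators is Mather's plan \cite{MA}. Infinite compositions on shrinking supports are used by Fathi \cite{FA}, and the passage from perfectness to simplicity is that of Epstein \cite{EP} and Thurston. The formula in Theorem \ref{lin} is akin to Bony's paralinearization \cite{BO} and to the extension formula for Jacobians in \cite{BN}. Avila \cite{AV} uses Whitney decompositions for conservative maps, and Lemma \ref{split} is a version of solenoidal Lipschitz truncation \cite{BDF}. The link between spectral gaps and bounded solutions of linear cohomological equations goes back to \cite{RO,WI}.

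\subsection{Limitations.}
The case $r=1$ is not settled here, because the proof of Theorem \ref{lin} breaks down (Remark \ref{r1}). Theorem \ref{main} does not cover surfaces, where Lemma \ref{bra} fails because of the Calabi invariant. We obtain no explicit bound on the number of commutators.

\section{\textbf{Notation and conventions}}

\subsection{Spaces of maps}
Throughout, $n,r\geq2$, and $C,c$ denote positive constants depending only on $n$ and $r$. Composition is written as a product, and $[a,b]=aba^{-1}b^{-1}$. We write $\BB_R$ for the open ball of radius $R$ about $0$, and $|S|$ for Lebesgue measure. The letter $E$ denotes an open subset of $\BB_{10}$, and $d=d_E$ is the distance to its complement.

\begin{defn}
$C^r_E$ is the Banach space of $C^r$ vector fields on $\R^n$ whose derivatives of order $\leq r$ vanish outside $E$, with norm $\|Y\|=\sup|D^rY|$. If $f-\id\in C^r_E$, we write $\|f\|$ for $\|f-\id\|=\sup|D^rf|$. The diffeomorphisms $f$ with $f-\id\in C^r_E$ and $\det Df=1$ form a group $G(E)$.
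\end{defn}

By Taylor's formula,
\begin{equation}\label{tay}
|D^jY|\leq C\|Y\|\,d^{\,r-j}\qquad(Y\in C^r_E,\ 0\leq j\leq r).
\end{equation}
Conversely, a field that is $C^r$ in $E$, is zero outside $E$, and satisfies $|D^jY|=o(d^{\,r-j})$ as $d\to0$ for all $j\leq r$ belongs to $C^r_E$.

If $\|g\|\leq c$, then $g$ is a diffeomorphism and $\|g^{-1}\|\leq C\|g\|$. The chain rule gives
\begin{equation}\label{ch}
|D^r(Y\circ g)-(D^rY)\circ g|\leq C\|Y\|\,\|g\|.
\end{equation}
Hence, for $\|f\|,\|g\|\leq c$,
\begin{equation}\label{comp}
\begin{aligned}
D^r(fg)&=(D^rf)\circ g+D^rg+O(\|f\|\,\|g\|),\\
D^r(fg^{-1})&=\big(D^r(f-g)\big)\circ g^{-1}+O(\|f-g\|\,\|g\|).
\end{aligned}
\end{equation}
If $\gamma$ is a smooth diffeomorphism supported in $\BB_{10}$, then $\|\gamma f\gamma^{-1}\|\leq C'\|f\|$, where $C'$ depends on the $C^{r+1}$ norms of $\gamma^{\pm1}$.

\subsection{Whitney cubes and mollifiers}
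We decompose $E$ into closed dyadic cubes $Q$ with disjoint interiors and sides $\ell_Q$, such that $100\sqrt n\,\ell_Q\leq d\leq C\ell_Q$ on $Q$. The concentric cubes $4Q$ have overlap at most $C$, and $d$ is comparable to $\ell_Q$ on $4Q$. We fix a partition of unity $\phi_Q$ on $E$ with $\supp\phi_Q\subset2Q$ and $|D^j\phi_Q|\leq C\ell_Q^{-j}$ for $j\leq r+2$.

Fix $\rho\in C_c^\infty(\BB_{1/2})$ with integral $1$ and vanishing moments of orders $1,\dots,r+1$, and put $\beta(x)=x\rho(x)$. With the notation $\rho_t(x)=t^{-n}\rho(x/t)$ we have
\begin{equation}\label{heat}
\partial_t\rho_t=-\dv\beta_t.
\end{equation}
The moments of $\beta$ of order $\leq r$ vanish, so its components are sums of $r$-th derivatives of test functions in $\BB_1$ with integral zero. Thus, for $Y$ of class $C^r$ and any constant tensor $T$,
\begin{equation}\label{mol}
|D^j(\beta_t*Y)(x)|\leq Ct^{r-j}\fint_{B(x,t)}|D^rY-T|\qquad(0\leq j\leq r+2).
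\end{equation}

\subsection{Potentials}\label{pot}
If $\psi$ is a field of antisymmetric matrices, the vector field $(\dv\psi)^j=\sum_k\partial_k\psi^{jk}$ is divergence-free. By the Poincar\'e lemma, a divergence-free $C^r$ field $V$ on a ball has such a \emph{potential} $\psi$, depending linearly on $V$, with $\|\psi\|_{C^r}\leq C'\|V\|_{C^r}$. If $V$ is compactly supported in the ball, $\psi$ can be taken compactly supported there too, and smooth if $V$ is smooth (see \cite{CM}). For a smooth function $\chi$, the field
\[
\dv(\chi\psi)=\chi V+\psi\nabla\chi
\]
is divergence-free and still of class $C^r$. This is how we cut off divergence-free fields.

\section{\textbf{Linearization of the Jacobian with control of support}}

\begin{thm}\label{lin}
There is a map $\cZ_E:C^r_E\to C^r_E$, which is a sum of homogeneous polynomials of degrees $2,\dots,n$ with norms at most $C$, such that $W_E(Y):=Y+\cZ_E(Y)$ satisfies
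\begin{equation}\label{id}
\dv W_E(Y)=\det(I+DY)-1.
\end{equation}
Consequently, for $V\in C^r_E$ with $\|V\|\leq c$ there is a diffeomorphism $\cE_E(V)$, depending smoothly on $V$, such that $\cE_E(V)-\id\in C^r_E$ and
\begin{equation}\label{chart}
\det D\cE_E(V)=1+\dv V,\qquad\|\cE_E(V)-\id-V\|\leq C\|V\|^2.
\end{equation}
Every $f\in G(E)$ with $\|f\|\leq c/2$ equals $\cE_E(V)$ for a divergence-free $V$. The constants do not depend on $E$.
\end{thm}

\begin{proof}
By homogeneity we may assume $\|Y\|\leq1$.

(A) \emph{A path from $Y$ to $0$.} In $E$ put
\[
Y_s=\sum_Q\phi_Q\,(\rho_{s\ell_Q}*Y)\quad(0<s\leq1),\qquad Y_s=(2-s)Y_1\quad(1\leq s\leq2).
\]
These fields are smooth, and $Y_s\to Y$ in $C^r_{\rm loc}(E)$ as $s\to0$. By \eqref{tay}, \eqref{heat} and \eqref{mol}, for $0\leq j\leq r$,
\[
|D^jY_s|\leq Cd^{\,r-j},\qquad|D^{r+1}Y_s|\leq\frac C{sd},\qquad|D^j\partial_sY_s|\leq Cs^{r-1-j}d^{\,r-j}.
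\]
Let $a_s=\operatorname{adj}(I+DY_s)-I$, where $\operatorname{adj}$ denotes the adjugate matrix. This is a polynomial in $DY_s$ without constant term. Hence, for $0\leq i\leq r-1$,
\begin{equation}\label{as}
|D^ia_s|\leq Cd^{\,r-1-i},\qquad|D^ra_s|\leq\frac C{sd},\qquad|\partial_sa_s|\leq Cs^{r-2}d^{\,r-1}.
\end{equation}
Define $\cZ_E(Y)=0$ outside $E$, and
\[
\cZ_E(Y)=-\int_0^2a_s\,\partial_sY_s\,ds\quad\text{in }E.
\]

(B) \emph{The integral converges in $C^r$.} Let $j\leq r$, and expand $D^j(a_s\partial_sY_s)$ into terms $D^ia_s\,D^{j-i}\partial_sY_s$. A term with $i\leq r-1$ and $j-i\leq r-1$ is at most $Cd^{\,2r-1-j}$. The term with $i=j=r$ is at most $Cs^{r-2}d^{\,r-1}$. The only remaining term is
\[
a_s\,\partial_sD^rY_s=\partial_s(a_sD^rY_s)-(\partial_sa_s)D^rY_s.
\]
Here $a_sD^rY_s$ is at most $Cd^{\,r-1}$ and converges locally uniformly as $s\to0$. The last term is at most $Cd^{\,r-1}$ by \eqref{as}. So the integral converges in $C^r_{\rm loc}(E)$, and
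\[
|D^j\cZ_E(Y)|\leq Cd^{\,r-1}d^{\,r-j}\qquad(0\leq j\leq r).
\]
As $r\geq2$, this gives $\cZ_E(Y)\in C^r_E$ and $\|\cZ_E(Y)\|\leq C$. The same estimates apply to each homogeneous part of $a_s$. Since $Y_s$ is linear in $Y$, the map $\cZ_E$ is a polynomial of the stated kind.

(C) \emph{The identity.} By Piola's identity,
\[
\partial_s\big(\det(I+DY_s)-\dv Y_s\big)=\operatorname{tr}(a_sD\partial_sY_s)=\dv(a_s\partial_sY_s).
\]
Integrating from $0$ to $2$ gives \eqref{id} in $E$. Outside $E$ both sides vanish.

(D) \emph{Inversion.} By polarization, $\|D\cZ_E(Y)\|\leq C\|Y\|$ on the unit ball. The contraction principle shows that $W_E$ has a smooth inverse near $0$, with constants depending only on $n$ and $r$. Put $\cE_E(V)=\id+W_E^{-1}(V)$. For $f\in G(E)$, take $V=W_E(f-\id)$.
\end{proof}

\begin{rem}\label{r1}
For $r=1$ the last bound in \eqref{as} is $C/s$, which is not integrable.
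\end{rem}

\section{\textbf{Solution of the Jacobian equation in class $C^r$}}

This section is not needed for Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{jac}]
Assume (1), and choose an open set $E\Subset\varOmega$ containing $\supp(\varphi-\id)$. After a dilation $E\subset\BB_{10}$, and $V=W_E(\varphi-\id)$ gives (2).

Assume (2). Call two densities \emph{equivalent} if one is the pullback of the other by a $C^r$ diffeomorphism compactly supported in $\varOmega$.

(A) \emph{Claim. Each $p\in\varOmega$ has a neighbourhood $O_p$ and a number $\tau>0$ such that $1+\dv U$ and $1+\dv(U+Z)$ are equivalent whenever $\|U-V\|_{C^r}\leq\tau$, $\|Z\|_{C^r}\leq\tau$ and $\supp Z\subset O_p$.}

Take $O_p=B(p,\lambda)$ and put
\[
\widehat U(x)=\frac{U(p+\lambda x)-V(p)-\lambda DV(p)x}{\lambda f(p)},\qquad\widehat Z(x)=\frac{Z(p+\lambda x)}{\lambda f(p)}.
\]
In the variable $x$, and after division by $f(p)$, the two densities become $1+\dv\widehat U$ and $1+\dv(\widehat U+\widehat Z)$. Choosing first $\lambda$ and then $\tau$ small, we make $\widehat U$ and $\widehat Z$ as small as we wish in $C^r(\BB_6)$.

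Multiplying $\widehat U$ by a cutoff and applying Theorem \ref{lin}, we get a diffeomorphism $\psi$ close to $\id$ with $\det D\psi=1+\dv\widehat U$ on $\BB_5$. Cutting off $\psi^{-1}-\id$, we get a small $Y\in C^r_{\BB_3}$ such that $\theta=\id+Y$ equals $\psi^{-1}$ on $\BB_2$. Put
\[
Z'=DW_{\BB_3}(Y)[\widehat Z\circ\theta]\in C^r_{\BB_3}.
\]
Differentiating \eqref{id} along the path $(\id+t\widehat Z)\circ\theta$ at $t=0$ gives
\[
(\dv Z')\,dx=\theta^*(\dv\widehat Z\,dx)=(\psi^{-1})^*(\dv\widehat Z\,dx),
\]
because $\widehat Z$ is supported in $\BB_1$. Hence $q=\psi^{-1}\cE_{\BB_3}(Z')\psi$ is supported in $\BB_4$ and satisfies $q^*\psi^*dx=\psi^*dx+\dv\widehat Z\,dx$. This proves the Claim.

(B) \emph{Reduction to smooth data.} Cover a compact neighbourhood of $\supp V$ in $\varOmega$ by finitely many sets $O_p$, and take a subordinate partition of unity $\chi_a$. Let $V_0$ be a mollification of $V$, close to $V$ in $C^r$. Add the fields $\chi_a(V_0-V)$ to $V$ one at a time. By the Claim, $f$ is equivalent to $1+\dv V_0$. This smooth positive density is equivalent to $1$ by Moser's method \cite{MO}, that is, by the flow of $-V_0/(1+t\dv V_0)$.
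\end{proof}

\begin{proof}[Proof of Corollary \ref{paste}]
We may assume $g(0)=0$ and $Dg(0)=I$. Then $g_\lambda(x)=g(\lambda x)/\lambda$ equals $\id+F$ with $\|F\|_{C^r(\BB_5)}=O(\lambda)$. Let $\chi\in C_c^\infty(\BB_5)$ equal $1$ on $\BB_4$.

The field $U=W_{\BB_5}(\chi F)$ is divergence-free on $\BB_4$. Subtracting a divergence-free cutoff of it (Section \ref{pot}), we obtain a $C^r$ field $U'$ that vanishes on $\BB_2$, with $\dv U'=\dv U$ and $\|U'\|=O(\lambda)$. Let $E=\BB_5\setminus\overline{\BB_1}$ and
\[
h=(\id+\chi F)\circ\cE_E(U')^{-1}.
\]
Then $h\in G(\BB_5)$, $\|h\|=O(\lambda)$ and $h=g_\lambda$ on $\BB_1$. So $g_\lambda h^{-1}$ is the identity near $0$. For small $\lambda$, the map $\widehat g(x)=\lambda\,g_\lambda h^{-1}(x/\lambda)$ has the required properties.
\end{proof}

\section{\textbf{Splitting relative to an open set}}

\begin{lem}\label{split}
Let $V\in C^r_{\BB_{10}}$ be divergence-free. There are divergence-free $C^r$ fields $V_Q$, indexed by the Whitney cubes of $E$ and supported in $2Q$, with these properties:
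\begin{enumerate}
\item $\|V_Q\|\leq C\|V\|$, and $\sum a_QV_Q$ converges in $C^r_E$ for all bounded coefficients $a_Q$;
\item $V^\flat=V-\sum V_Q$ is smooth in $E$, and for $x\in E$ and $j=r,r+1$,
\[
|D^jV^\flat(x)|\leq Cd(x)^{r-j}\fint_{B(x,2d(x))}|D^rV|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Define antisymmetric matrix fields
\[
\psi_\ell^{jk}=\int_0^\ell\big(\beta^k_t*V^j-\beta^j_t*V^k\big)\,dt.
\]
By \eqref{heat} and $\dv V=0$, we have $\dv\psi_\ell=V-\rho_\ell*V$. Put
\[
V_Q=\dv(\phi_Q\psi_{\ell_Q})=\phi_Q(V-\rho_{\ell_Q}*V)+\psi_{\ell_Q}\nabla\phi_Q.
\]
Let $\varpi\leq2\|V\|$ be the modulus of continuity of $D^rV$. For $j\leq r$,
\[
|D^j\psi_\ell|\leq C\ell^{r+1-j}\varpi(\ell),\qquad|D^j(V-\rho_\ell*V)|\leq C\ell^{r-j}\varpi(\ell).
\]
These follow from \eqref{mol}, except for the second bound with $j=r$, which is immediate. Hence $\|V_Q\|\leq C\varpi(\ell_Q)$. The supports have bounded overlap, and only finitely many cubes exceed a given size, so (1) follows.

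Fix $x\in E$ and let $\ell=d(x)$. Near $x$ we have $V=\rho_\ell*V+\sum\dv(\phi_Q\psi_\ell)$, and therefore
\[
V^\flat=\rho_\ell*V+\sum_Q\dv\big(\phi_Q(\psi_\ell-\psi_{\ell_Q})\big).
\]
If $x\in2Q$, then $\psi_\ell-\psi_{\ell_Q}$ is an integral over values $t\in[\ell/C,\ell]$. So \eqref{mol} with $T=0$ gives (2).
\end{proof}

By \eqref{comp}, composing two maps displaces the $r$-th derivative of one of them by the other. The next lemma shows that, after a conjugation, a map carried by $E$ can be added to any small map with a displacement much smaller than $d_E$.

\begin{lem}\label{ins}
Let $E\subset E'\subset\BB_{10}$ be open. Let $\Phi\in G(E')$ and $h\in G(E)$ have norms at most $\eps\leq c$. There is $k\in G(E)$ with $\|k\|\leq C\eps$ such that
\[
\big|D^r(\Phi\,k^{-1}hk)-D^r\Phi-(D^rh)\circ k\big|\leq C\eps^2.
\]
\end{lem}

\begin{proof}
Write $\Phi=\cE_{E'}(V)$, split $V$ relative to $E$ by Lemma \ref{split}, and put $k=\cE_E(\sum V_Q)$. By \eqref{chart}, $\|\Phi-k-V^\flat\|\leq C\eps^2$.

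Let $u=k^{-1}hk\in G(E)$. Since $\Phi u=(\Phi-k)\circ u+hk$, formulas \eqref{ch} and \eqref{comp} give
\begin{align*}
D^r(\Phi u)&=(D^rV^\flat)\circ u+(D^rh)\circ k+D^rk+O(\eps^2),\\
D^r\Phi&=D^rV^\flat+D^rk+O(\eps^2).
\end{align*}
Outside $E$ we have $u=\id$. In $E$ we have $|u-\id|\leq C\eps d^{\,r}\leq d/2$ by \eqref{tay}, and $|D^{r+1}V^\flat|\leq C\eps/d$ by Lemma \ref{split}. Hence $|(D^rV^\flat)\circ u-D^rV^\flat|\leq C\eps^2$.
\end{proof}

\section{\textbf{Spreading sets of small measure}}

From now on we use the homothety $A(x)=x/2$ and the balls
\[
U=B\big(3e_1,\tfrac32\big),\qquad B_j=B\big(\tfrac{18}5e_1,\tfrac{j+1}{10}\big)\quad(0\leq j\leq5).
\]
All the $B_j$, and also $A(B_0)$, are relatively compact in $U$. The balls $A^kU$ with $k\geq0$ of a given parity are pairwise disjoint.

Let $\mathcal O\subset SL(n,\R)$ be the set of matrices $\exp X$ with $\operatorname{tr}X=0$ and operator norm $|X|<1/100$. Each $g\in\mathcal O$ is $2$-bi-Lipschitz and maps $B_j$ into $B_{j+1}$.

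We use the following result. It is \cite[Corollary C]{BIS} for the dense subgroup $SL(n,\mathbb Q)$ of $SL(n,\R)$ and the homogeneous space $\R^n\setminus\{0\}$, with its invariant Lebesgue measure.

\begin{thm}[Boutonnet, Ioana, Salehi Golsefidy]\label{gap}
Let $\Lambda\Subset\R^n\setminus\{0\}$ be measurable and let $\mathcal O'$ be a neighbourhood of the identity in $SL(n,\R)$. There are a finite set $T\subset\mathcal O'$ and a finite dimensional subspace $\mathcal V\subset L^2(\Lambda)$ such that
\[
\mathcal Pu=\frac1{2\#T}\sum_{g\in T}\big(u\circ g+u\circ g^{-1}\big)
\]
satisfies $\|\mathcal Pu\|_2\leq\frac12\|u\|_2$ for all $u\in L^2(\Lambda)$ orthogonal to $\mathcal V$.
\end{thm}

\begin{lem}\label{exp}
For each $\kappa>1$ there are $g_1,\dots,g_L\in\mathcal O$ and $\eta_0>0$ such that $|\bigcup_ig_iS|\geq\kappa|S|$ for every measurable $S\subset B_4$ with $|S|\leq\eta_0$.
\end{lem}

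\begin{proof}
Choose $m$ with $2^m\geq\kappa$, and a symmetric neighbourhood $\mathcal O'$ of the identity with $(\mathcal O')^m\subset\mathcal O$. Apply Theorem \ref{gap} with $\Lambda=B_5$, and let $T'=T\cup T^{-1}$.

For $S\subset B_5$ and $v\in\mathcal V$ we have $|\langle1_S,v\rangle|\leq|S|^{1/2}\|v1_S\|_2$. So, if $|S|$ is small, the projection of $1_S$ on $\mathcal V$ has norm at most $\frac16|S|^{1/2}$. Then $\|\mathcal P1_S\|_2\leq\frac23|S|^{1/2}$, and
\[
|S|=\int\mathcal P1_S\leq\tfrac23|S|^{1/2}|T'S|^{1/2}.
\]
Thus $|T'S|\geq2|S|$. For $S\subset B_4$ of small enough measure this can be iterated $m$ times. Take the $g_i$ to be the elements of $(T')^m$.
\end{proof}

\begin{lem}\label{wei}
For each $\theta>0$ there are $g_1,\dots,g_L\in\mathcal O$ and $\eta_1>0$ with the following property. If $E\subset B_3$ is open and $|E|\leq\eta_1$, there are weights $w_{Q,i}\geq0$, indexed by the Whitney cubes of $E$ and by $i\leq L$, such that
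\[
\sum_iw_{Q,i}=1\ \text{ for every }Q,\qquad\sum_{Q,i}w_{Q,i}\,1_{g_i(4Q)}\leq\theta\ \text{ everywhere.}
\]
\end{lem}

\begin{proof}
Take the $g_i$ from Lemma \ref{exp}, with $\kappa$ to be chosen.

(A) \emph{The dual statement.} By compactness of a product of simplices, it suffices to treat finite families of Whitney cubes. For such a family only finitely many constraints are distinct. By the minimax theorem it is then enough to prove, for every probability measure $\mu$ on $\R^n$, that
\[
\sum_Qa(Q)\leq\theta,\qquad\text{where }a(P)=\min_i\mu\big(g_i(4P)\big).
\]

(B) \emph{Stopping cubes.} Fix a dyadic $\ell_0$ with $1/40<\sqrt n\,\ell_0\leq1/20$. Consider the dyadic cubes of side at most $\ell_0$ that meet $B_3$. They lie in $B_4$ and include the Whitney cubes of $E$.

Let $t\geq\ell_0^{-n}$. Call $P$ a \emph{stopping cube} if it is maximal among these cubes with the property $a(P)>t|P|$. No cube of side $\ell_0$ has this property. Comparing a stopping cube with its parent therefore gives $a(P)\leq2^nt|P|$.

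Let $S$ be the union of the stopping cubes. The Hardy--Littlewood maximal function of $\mu$ is at least $ct$ on $g_iP$, for every stopping cube $P$ and every $i$. By the weak type inequality, $|\bigcup_ig_iS|\leq C/t$, and in particular $|S|\leq C/t$. Fix $t$ so large that $C/t\leq\eta_0$. Lemma \ref{exp} then improves the bound to $|S|\leq C/(\kappa t)$.

(C) \emph{Summation.} The Whitney cubes with $a(Q)\leq t|Q|$ contribute at most $t|E|$. Every other Whitney cube lies in a stopping cube $P$. The cubes $4Q$ with $Q\subset P$ lie in $4P$ and have bounded overlap. Using the index $i$ that realizes $a(P)$, we get $\sum_{Q\subset P}a(Q)\leq Ca(P)$. Hence
\[
\sum_Qa(Q)\leq t|E|+Ct|S|\leq t|E|+C/\kappa.
\]
Choose $\kappa>1$ with $C/\kappa\leq\theta/2$, then $t$ as above, and finally $\eta_1=\theta/(2t)$.
\end{proof}

\section{\textbf{Reduction of the norm modulo commutators}}

\begin{thm}\label{red}
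Let $n\geq3$ and $\delta>0$. There are $N,K,\eps_0>0$ such that every $f\in G(B_0)$ with $\|f\|\leq\eps\leq\eps_0$ can be written
\[
f=[a_1,b_1]\cdots[a_N,b_N]\,f',
\]
where $a_i,b_i\in G(U)$ have norms at most $K\sqrt\eps$, $f'\in G(A(B_0))$, and $\|f'\|\leq\delta\eps$.
\end{thm}

\begin{proof}
We use parameters $\theta,\eta,\sigma,m$, chosen in this order in terms of $\delta$. The number $\eps_0$ is chosen last. Constants in $O(\cdot)$ may depend on the parameters, but not on $f$ or $\eps$. As before, $C$ depends only on $n$ and $r$.

(A) \emph{Permitted operations.} For elements of $G(U)$ of norm $O(\sqrt\eps)$, write $h\sim h'$ if $h=sh'$, where $s$ is a product of $O(1)$ commutators of elements of $G(U)$ of norm $O(\sqrt\eps)$. A conjugate of such an $s$ by an element of norm $O(\sqrt\eps)$ has the same form. So in a product of $O(1)$ factors we may permute the factors, replace them by equivalent ones, or conjugate them by elements of norm $O(\sqrt\eps)$, without leaving the equivalence class.

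We also have
\begin{equation}\label{flow}
\gamma h\gamma^{-1}\sim h\qquad\text{if }\|h\|=O(\eps),
\end{equation}
when $\gamma$ is the time-one map of a smooth divergence-free field supported in $U$ with $C^{r+1}$ norm $O(1)$. To see this, let $\nu=\lceil\eps^{-1/2}\rceil$, and let $b$ be the time-$1/\nu$ map. Put $h_j=b^jhb^{-j}$ and $P=h_0h_1\cdots h_{\nu-1}$. Then $\|b\|=O(\sqrt\eps)$ and $\|h_j\|=O(\eps)$. By \eqref{comp},
\[
1+C\|P\|\leq\prod_j(1+C\|h_j\|),
\]
so $\|P\|=O(\sqrt\eps)$. Finally $h_\nu=P^{-1}h_0\,bPb^{-1}\sim h_0$, which is \eqref{flow}.

Cutting off constant or traceless linear fields, we may thus conjugate by a translation, or by an element of $\mathcal O$, as long as the support stays in a fixed compact subset of $U$ during the motion.

(B) \emph{Making the map small in $C^0$.} We find $f_1\in G(B_1)$ with
\[
f_1\sim f,\qquad\|f_1\|\leq C\eps,\qquad\sup|f_1-\id|\leq C\sigma\eps.
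\]
The divergence-free fields in $C^r_{B_0}$ of norm at most $2$ form a precompact set in $C^0$. By mollification, there is a finite list of smooth divergence-free fields, supported in $B_1$ and of norm at most $2$, that is $\sigma$-dense in this set for the $C^0$ distance.

By Theorem \ref{lin}, $f-\id=\epsilon V+O(\eps^2)$ with $V$ in that set. Let $V_0$ be a field from the list within $\sigma$ of $V$. By Lemma \ref{bra} in the Appendix, $V_0$ is a finite sum of Lie brackets of smooth divergence-free fields supported in $B_1$. The product $s$ of the corresponding commutators of time-$\sqrt\eps$ flows satisfies $\|s-\id-\eps V_0\|=O(\eps^{3/2})$. Take $f_1=s^{-1}f$.

(C) \emph{Making the $r$-th derivative small in $L^1$.} We find $f_2\in G(B_2)$ with
\[
f_2\sim f,\qquad\|f_2\|\leq C\eps,\qquad\int|D^rf_2|\leq\eta\eps.
\]
Write $f_1=\cE_{B_1}(V)$, and put $p_i=\cE_{B_1}(iV/m)$ and $h_i=p_ip_{i-1}^{-1}$. Then $f_1=h_m\cdots h_1$. By \eqref{chart} and \eqref{comp}, for small $\eps$,
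\[
\|h_i\|\leq C\eps/m,\qquad\sup|h_i-\id|\leq C\sigma\eps/m.
\]
Let $t_1,\dots,t_m$ be independent random vectors with a fixed smooth density $\zeta$ supported in $\BB_{1/10}$. Put $\Psi_0=\id$ and
\[
\Psi_i(x)=h_i\big(\Psi_{i-1}(x)-t_i\big)+t_i.
\]
Then $\Psi_m\in G(B_2)$, and $\Psi_m\sim f_1$ by (A). By \eqref{comp},
\[
D^r\Psi_m(x)=\sum_{i=1}^m\xi_i(x)+O(\eps^2),\qquad\xi_i(x)=(D^rh_i)\big(\Psi_{i-1}(x)-t_i\big).
\]
Since $|\xi_i|\leq C\eps/m$, we always have $\|\Psi_m\|\leq C\eps$.

The expectation of $\xi_i(x)$ given $t_1,\dots,t_{i-1}$ is the value of $(D^r\zeta)*(h_i-\id)$ at $\Psi_{i-1}(x)$. It is therefore at most $C\sigma\eps/m$. After these conditional expectations are subtracted, the $\xi_i(x)$ are orthogonal. Hence
\[
\mathbb E\int|D^r\Psi_m|\leq C\big(\sigma+m^{-1/2}\big)\eps+O(\eps^2).
\]
Choose $\sigma$ and $m$ so that the right side is at most $\eta\eps$ for small $\eps$. Then take $f_2=\Psi_m$ for a suitable outcome.

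(D) \emph{Isolating a set of small measure.} Now write $f_2=\cE_{B_2}(V)$, so that $\|V\|\leq C\eps$ and $\int|D^rV|\leq2\eta\eps$. Let $E$ be the union of the open balls on which the mean of $|D^rV|$ exceeds $\theta\eps$. Each of them meets $B_2$, and $|E|\leq C\eta/\theta$ by the Vitali covering lemma. Let $g_1,\dots,g_L$ and $\eta_1$ be given by Lemma \ref{wei} for $\theta$. Choose $\eta$ so small that $E\subset B_3$ and $|E|\leq\eta_1$.

Split $V$ relative to $E$ by Lemma \ref{split}. Outside $E$ we have $|D^rV^\flat|=|D^rV|\leq\theta\eps$. For $x\in E$ the ball $B(x,2d(x))$ is not contained in $E$, so the mean of $|D^rV|$ on it is at most $\theta\eps$. Thus $\|V^\flat\|\leq C\theta\eps$. Put
\[
k=\cE_E\Big(\sum_QV_Q\Big)\in G(E),\qquad u=f_2k^{-1}\in G(B_3).
\]
By \eqref{chart} and \eqref{comp}, $\|u\|\leq C\theta\eps$.

(E) \emph{Spreading $k$.} With the weights of Lemma \ref{wei}, define afresh
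\[
V_i=\sum_Qw_{Q,i}V_Q,\qquad p_i=\cE_E(V_1+\dots+V_i),\qquad h_i=p_ip_{i-1}^{-1}.
\]
Then $h_i\in G(E)$, $k=h_L\cdots h_1$, and
\[
D^rh_i=(D^rV_i)\circ p_{i-1}^{-1}+O(\eps^2).
\]
By \eqref{tay}, $p_{i-1}$ moves the points of $2Q$ by $O(\eps)\ell_Q$, so it maps $2Q$ into $3Q$. Hence the maps $\widetilde h_i=g_ih_ig_i^{-1}\in G(g_iE)$ satisfy
\[
|D^r\widetilde h_i|\leq C\eps\sum_Qw_{Q,i}\,1_{g_i(3Q)}+O(\eps^2).
\]
Moreover $\widetilde h_i\sim h_i$ by (A).

Put $\Phi_0=\id$ and $\Phi_i=\Phi_{i-1}\,k_i^{-1}\widetilde h_ik_i$, where $k_i\in G(g_iE)$ is given by Lemma \ref{ins} applied to $\Phi_{i-1}$ and $\widetilde h_i$, with $E'=B_4$. All these maps have norm $O(\eps)$. So $\Phi_L\sim k$ and
\[
D^r\Phi_L=\sum_{i=1}^L(D^r\widetilde h_i)\circ k_i+O(\eps^2).
\]
By \eqref{tay} for the open set $g_iE$, the map $k_i^{-1}$ sends $g_i(3Q)$ into $g_i(4Q)$. Therefore
\[
|D^r\Phi_L|\leq C\eps\sum_{Q,i}w_{Q,i}\,1_{g_i(4Q)}+O(\eps^2)\leq C\theta\eps.
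\]
Thus $f_3=u\,\Phi_L\in G(B_4)$ satisfies $f_3\sim f$ and $\|f_3\|\leq C\theta\eps$.

(F) \emph{Moving the support.} Write $f_3=\cE_{B_4}(V)$. The path $\cE_{B_4}(tV)$, $0\leq t\leq1$, is the flow of a divergence-free field $X_t\in C^r_{B_4}$, continuous in $t$, with $\|X_t\|\leq C\theta\eps$. Take potentials supported in $B_5$, and a fixed partition of unity on $\overline{B_5}$ subordinate to balls of radius $1/50$. By Lemma \ref{frag} in the Appendix, $f_3$ is a product of at most $C$ volume preserving maps of norm at most $C\theta\eps$, each supported in one of these balls.

Translate each factor into $A(B_0)$ along a segment in $U$, and let $f'$ be the product of the translated factors. Then $f'\sim f$ and $\|f'\|\leq C\theta\eps$. It remains to take $\theta=\delta/C$.
\end{proof}

\section{\textbf{The main result}}

We first turn the iteration of Theorem \ref{red} into a finite product of commutators.

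\begin{thm}\label{loc}
Let $n\geq3$. There are $N,K,\eps_0>0$ such that every $f\in G(B_0)$ with $\|f\|\leq\eps_0$ is a product of $2N$ commutators of elements of $G(\BB_5)$ of norm at most $K\|f\|^{1/2}$.
\end{thm}

\begin{proof}
Let $\eps=\|f\|$ and $\delta=4^{-r}$. Conjugation by $A$ preserves the condition $\det Dh=1$, and $\|AhA^{-1}\|=2^{r-1}\|h\|$. Starting from $f_0=f$, Theorem \ref{red} gives $f_k\in G(B_0)$ with $\|f_k\|\leq\delta^k\eps$ and
\[
f_k=s_k\,Af_{k+1}A^{-1}.
\]
Here $s_k$ is a product of $N$ commutators of elements of $G(U)$ of norm at most $K2^{-kr}\sqrt\eps$.

Put $F_k=A^kf_kA^{-k}$ and $S_k=A^ks_kA^{-k}$. Then $F_k=S_kF_{k+1}$, and these three maps lie in $G(A^kU)$. We have $\|F_k\|\leq2^{-k}\eps$, and the entries of the $N$ commutators in $S_k$ have norms at most $K2^{-k}\sqrt\eps$.

For $k$ of a given parity the balls $A^kU$ are disjoint. So the products over even $k$, or over odd $k$, of the $F_k$, of the $S_k$, and of each commutator entry converge to elements of $G(\BB_5)$. With the evident notation, $S^{\rm ev}$ and $S^{\rm odd}$ are each products of $N$ commutators with entries of norm at most $K\sqrt\eps$, and
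\[
F^{\rm ev}=S^{\rm ev}F^{\rm odd},\qquad F^{\rm odd}=S^{\rm odd}F_0^{-1}F^{\rm ev}.
\]
Hence $f=F_0=S^{\rm ev}S^{\rm odd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By an \emph{isotopy} we mean the flow $f_t$, $0\leq t\leq1$, of a divergence-free field $X_t$ that is piecewise continuous in $t$ with values in $C^r$.

(A) \emph{Every element of $\Diff^r_\omega(M)_0$ is the endpoint of an isotopy.} Fix a Riemannian metric with volume form $\omega$. The diffeomorphisms near $\id$ are the maps $\exp Y$, with $Y$ a small $C^r$ vector field. Write $(\exp Y)^*\omega=J(Y)\omega$.

Cover $M$ by finitely many charts $O_a\subset\BB_{10}$ in which $\omega$ is the standard form. Let $\chi_a$ be a subordinate partition of unity, and let $\widetilde\chi_a\in C_c^\infty(O_a)$ equal $1$ near $\supp\chi_a$. In the chart $O_a$ put
\[
W_a(Y)=W_{O_a}\big(\widetilde\chi_a\cdot(\exp Y-\id)\big).
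\]
This is a smooth map of Banach spaces, with derivative $Y\mapsto\widetilde\chi_aY$ at $0$. Near $\supp\chi_a$ we have $\dv W_a(Y)=J(Y)-1$. Hence
\[
\dv\sum_a\chi_aW_a(Y)=J(Y)-1+e(Y),\qquad e(Y)=\sum_ad\chi_a\big(W_a(Y)\big).
\]
The function $e(Y)$ is of class $C^r$ and has mean zero, and $De(0)=0$. The operator $\nabla\Delta^{-1}$ is bounded from $C^r$ to $C^r$ on functions of mean zero. So
\[
W(Y)=\sum_a\chi_aW_a(Y)-\nabla\Delta^{-1}e(Y)
\]
is a smooth map on $C^r$ fields near $0$, with $W(0)=0$, $DW(0)=\id$ and $\dv W(Y)=J(Y)-1$.

By the inverse function theorem, each volume preserving $f$ near $\id$ equals $\exp W^{-1}(V)$ with $\dv V=0$. The path $\exp W^{-1}(tV)$ is an isotopy ending at $f$. Isotopies can be concatenated and reversed, so their endpoints form a connected open subgroup. This subgroup is $\Diff^r_\omega(M)_0$.

(B) \emph{The flux and its kernel.} The flux of an isotopy is
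\[
\int_0^1[\iota_{X_t}\omega]\,dt\in H^{n-1}(M;\R),
\]
and it is additive under concatenation. Let $\Gamma$ be the group of fluxes of closed isotopies. By (A) we obtain a homomorphism $\Flux$ from $\Diff^r_\omega(M)_0$ onto $H^{n-1}(M;\R)/\Gamma$. Let $\mathcal K$ be its kernel.

Each $f\in\mathcal K$ ends an isotopy $f_t$ of zero flux. Choose smooth divergence-free fields whose classes form a basis of $H^{n-1}(M;\R)$, and let $\phi_j^t$ be their flows. Let $c_j(t)$ be the coordinates of the flux of $f_t$ up to time $t$. Replacing $f_t$ by $\big(\prod_j\phi_j^{-c_j(t)}\big)f_t$ leaves the endpoints unchanged and makes $\iota_{X_t}\omega$ exact for all $t$.

By Hodge theory, $\iota_{X_t}\omega=d\alpha_t$, with $\alpha_t$ piecewise continuous in $t$ with values in $C^r$. For any smooth partition of unity $\chi_a$, the forms $d(\chi_a\alpha_t)$ are of class $C^r$. Subdivide the time interval and apply Lemma \ref{frag}. We conclude that, given any open cover of $M$, $f$ is a product of volume preserving maps, each arbitrarily $C^r$-close to $\id$ and supported in a member of the cover.

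(C) \emph{Simplicity.} Let $\mathcal N$ be a normal subgroup of $\mathcal K$ containing some $g\neq\id$. Choose a nonempty open set $O$ with $g(O)\cap O=\emptyset$. The group $\mathcal K$ is transitive on $M$. So each $p\in M$ has a neighbourhood $O_p$ that is disjoint from its image under a conjugate $g_p\in\mathcal N$ of $g$.

Identify an open subset of $O_p$ with $\BB_6$, in such a way that $\omega$ is a constant multiple of the standard form and $p$ lies in $B_0$. Small elements of $G(\BB_5)$ belong to $\mathcal K$, by Theorem \ref{lin} and Section \ref{pot}. If $a,b$ are two of them, then $g_pa^{-1}g_p^{-1}$ commutes with both, and so
\[
[a,b]=\big[[a,g_p],b\big]\in\mathcal N.
\]
By Theorem \ref{loc}, every volume preserving map supported in this copy of $B_0$ and close enough to $\id$ belongs to $\mathcal N$. Finitely many such copies cover $M$, so (B) gives $\mathcal N=\mathcal K$.

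Thus $\mathcal K$ is simple. It is not abelian, so it is perfect. The quotient by $\mathcal K$ is abelian, so $\mathcal K$ is the commutator subgroup.

(D) \emph{The case of $\R^n$.} After a dilation, a given element is a product of small elements of $G(\BB_1)$. By Theorem \ref{lin} and Section \ref{pot}, each of these ends an isotopy generated by fields with compactly supported $C^r$ potentials. The fragmentation in (B) and the argument in (C) then apply unchanged.
\end{proof}

\section{\textbf{Appendix}}

We include proofs of two standard facts in the form used above.

\begin{lem}\label{bra}
Let $n\geq3$. Every smooth divergence-free field with compact support in a ball is a finite sum of Lie brackets of such fields.
\end{lem}

\begin{proof}
Write the field as $\dv\psi$ with $\psi$ compactly supported in the ball, and regard $\psi$ as a bivector field. We may assume $\psi=u\,\partial_j\wedge\partial_k$. Choose $l\neq j,k$ and put $X=x_j\partial_j-x_l\partial_l$. The Lie derivative of $\psi$ is $\mathcal L_X\psi=(Xu-u)\,\partial_j\wedge\partial_k$, and therefore
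\[
\psi=\mathcal L_{\partial_j}(x_j\psi)-\mathcal L_{\partial_l}(x_l\psi)-\mathcal L_X\psi.
\]
For a divergence-free field $Y$ and any bivector field $\psi'$ we have $\dv\mathcal L_Y\psi'=[Y,\dv\psi']$. So $\dv\psi$ is a sum of three brackets. Finally, cut off $\partial_j$, $\partial_l$ and $X$ outside a neighbourhood of $\supp\psi$, as in Section \ref{pot}.
\end{proof}

\begin{lem}\label{frag}
On $M$ or on $\R^n$, let $K_a\subset O_a$, $1\leq a\leq m$, be compact and open sets respectively. Let $X_t^a$ be divergence-free fields supported in $K_a$, piecewise continuous in $t\in[0,1]$ with values in $C^r$, and of $C^r$ norm at most $\eps$. If $\eps$ is small, the time-one map of $\sum_aX^a_t$ is a product $h_1\cdots h_m$ of volume preserving maps, with $h_a$ supported in $O_a$ and within $C'\eps$ of $\id$ in $C^r$. The constant $C'$ does not depend on the fields.
\end{lem}

\begin{proof}
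Let $\varphi_a$ be the time-one map of $\sum_{b\leq a}X^b_t$, with $\varphi_0=\id$, and put $h_a=\varphi_{a-1}^{-1}\varphi_a$. The $C^r$ bound follows from Gronwall's inequality. A trajectory starting at distance more than $C'\eps$ from $K_a$ never meets $K_a$. So $\varphi_a=\varphi_{a-1}$ at such points.
\end{proof}

\begin{thebibliography}{BDF}
\bibitem[AV]{AV} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010).
\bibitem[B1]{B1} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).
\bibitem[B2]{B2} A. Banyaga, \emph{The Structure of Classical Diffeomorphism Groups}, Kluwer, 1997.
\bibitem[BO]{BO} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
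\bibitem[BY]{BY} J. Bourgain and A. Yehudayoff, \emph{Expansion in $SL_2(\R)$ and monotone expanders}, Geom. Funct. Anal. 23 (2013).
\bibitem[BIS]{BIS} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017); arXiv:1503.06473.
\bibitem[BDF]{BDF} D. Breit, L. Diening and M. Fuchs, \emph{Solenoidal Lipschitz truncation and applications in fluid mechanics}, J. Differential Equations 253 (2012).
\bibitem[BN]{BN} H. Brezis and H.-M. Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011).
\bibitem[BK]{BK} D. Burago and B. Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. 8 (1998).
\bibitem[CM]{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).
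\bibitem[CHS]{CHS} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. 199 (2024).
\bibitem[DM]{DM} B. Dacorogna and J. Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).
\bibitem[EM]{EM} D. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970).
\bibitem[EP]{EP} D. B. A. Epstein, \emph{The simplicity of certain groups of homeomorphisms}, Compositio Math. 22 (1970).
\bibitem[FA]{FA} A. Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\bibitem[MA]{MA} J. Mather, \emph{Commutators of diffeomorphisms I, II}, Comment. Math. Helv. 49 (1974) and 50 (1975).
\bibitem[MC]{MC} C. McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. 8 (1998).
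\bibitem[MO]{MO} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).
\bibitem[RO]{RO} J. Rosenblatt, \emph{Uniqueness of invariant means for measure-preserving transformations}, Trans. Amer. Math. Soc. 265 (1981).
\bibitem[T1]{T1} P. Teixeira, \emph{Dacorogna-Moser theorem on the Jacobian determinant equation with control of support}, arXiv:1608.06213.
\bibitem[T2]{T2} P. Teixeira, \emph{Addendum to: Dacorogna-Moser theorem on the Jacobian determinant equation with control of support}, arXiv:1705.01416.
\bibitem[T3]{T3} P. Teixeira, \emph{On the conservative pasting lemma}, arXiv:1611.01694.
\bibitem[WI]{WI} G. Willis, \emph{Continuity of translation invariant linear functionals on $C_0(G)$ for certain locally compact groups $G$}, Monatsh. Math. 105 (1988).
\end{thebibliography}

\end{document}
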